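\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\def\R{\mathbb{R}}
\def\ve{\varepsilon}
\def\p{\partial}
\def\qed{\hfill$\Box$\par\medskip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\sect}[1]{\par\vspace{1cm}\noindent{\large\textbf{#1}}\par\nopagebreak\bigskip}
\newcommand{\stm}[2]{\par\medskip\noindent\textbf{#1}\quad{\itshape #2}\par\medskip}
\newcommand{\pf}{\noindent\textbf{Proof}\quad}

\begin{document}

\begin{center}\Large\textbf{Scalar Curvature Rigidity of Nonnegatively Curved\\ Einstein Manifolds and Homogeneous Spaces}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sect{1. Introduction}

Positive scalar curvature limits the size of a manifold, and there are two ways to see this. The Dirac operator gives sharp constants, but it needs a spin condition and a non-zero index. Minimal hypersurfaces [SY1] need neither. They have two drawbacks of their own: they become singular in high dimensions, and they have given sharp constants for only a few model spaces.

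Christ and Lohkamp [CL] proposed to overcome the first drawback by shielding the singular set with conformal deformations. Descent through singular hypersurfaces is now available in all dimensions (cf. [BHHSZ], [BW], [BZ]). This paper deals with the second drawback. We show that, for a large class of models, a comparison theorem with \emph{some} constant implies the one with the \emph{sharp} constant.

Following Gromov [G1], a metric $h$ on a closed manifold is \emph{length extremal} if $g\ge h$ and $\scal_g\ge\scal_h$ imply $\scal_g=\scal_h$, and \emph{length rigid} if they imply $g=h$. Llarull [Ll] proved that round spheres are rigid. Min-Oo [Mi] and Goette and Semmelmann [GS] extended the Dirac method to symmetric spaces $G/H$ of compact type with $\operatorname{rk}G-\operatorname{rk}H\le1$; see [Li] and [LZ] for refinements and products. Gromov asked whether all compact symmetric spaces, and in particular the compact Lie groups, are extremal (cf. [G2], [G3]). For a group such as $SO(5)$ the relevant index vanishes. Here Sun and Dai [SD] proved rigidity among left invariant metrics. The spin condition was recently removed, for maps to the round sphere, by Wang, Wang, Xie and Zhu [WWXZ].

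To state our result, let $(M^n,g)$ and $(X^n,h)$, $n\ge2$, be closed connected oriented Riemannian manifolds, and let $f:M\to X$ be a smooth map of \emph{non-zero degree}. A \emph{normal homogeneous space} is a quotient $G/H$ of a compact Lie group, with the metric induced by a bi-invariant metric on $G$.

\stm{Theorem}{Assume that either
\begin{enumerate}
\item[(i)] $h$ has sectional curvature $\ge0$ and is Einstein with positive constant, or more generally has sectional curvature $\ge 0$ and a parallel positive Ricci tensor, or
\item[(ii)] $(X,h)$ is a normal homogeneous space.
\end{enumerate}
If $f$ is $1$-Lipschitz and $\scal_g\ge\scal_h$, then $\scal_g=\scal_h$. If in addition $\Ric_h>0$, then $f$ is a Riemannian covering.}

There is no assumption on spin structures, on the Euler characteristic or on the dimension. Taking $f=\mathrm{id}$, on the orientation cover if necessary, answers Gromov's question for lengths:

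\stm{Corollary}{Every symmetric space of compact type is length rigid, and so is every compact semisimple Lie group with a bi-invariant metric. Every homogeneous space of a compact Lie group carries a length extremal metric.}

Case (i) comes from an inequality which holds for all targets and needs no Lipschitz bound. Let $\kappa(h)\ge0$ be the least number such that
\[ \sum_{i\ne j}\sec_h(e_i,e_j)\,a_ia_j\le\kappa(h)\sum_i a_i^2 \tag{K}\]
for all orthonormal frames $(e_i)$ and all $a_i\ge0$. If $\sec_h\ge0$, then $2a_ia_j\le a_i^2+a_j^2$ shows that $\kappa(h)$ is at most the largest Ricci curvature. Norms of tensors are Hilbert--Schmidt norms, so that $|df|^2=\tr_gf^*h$.

\stm{Addendum}{For arbitrary $(X,h)$, the first eigenvalue of $-4\Delta+\scal_g-\kappa(h)|df|^2$ on $M$ is $\le0$. In case (i), the inequality $\scal_g\ge\tr_gf^*\Ric_h$ forces equality, and then $f$ is a totally geodesic covering.}

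The Dirac method, where it applies, also handles maps which only contract areas. For Einstein targets in (i), the Addendum covers such maps when their Lipschitz constant is at most $\sqrt{n-1}$, since then $|df|^2\le n$. We do not prove the unrestricted statement for areas.

\medskip
We outline the proof from three sides: the geometric steps (A), the underlying computation (B), and the origin of the tools (C).

\medskip
(A) We use Perelman's weighted scalar curvature [P] of a metric $g$ and a \emph{weight} $\mu=e^\psi\,dvol_g$,
\[ S(g,\mu)=\scal_g-2\Delta\psi-|d\psi|^2 . \]
Call $f:M\to(X,h)$ \emph{unobstructed} if for every constant $K_0$ there are $g'$, $\mu'$ with $S(g',\mu')\ge K_0$ and a $1$-Lipschitz map $(M,g')\to(X,h)$ homotopic to $f$.

\textbf{1.} We stretch $g$ along suitable $1$-forms and move $f$ a little. This lowers both the Lipschitz constant and $S$. If the sharp inequality fails, the first effect wins after rescaling. Iteration shows that $f$ is unobstructed (sections 2--4).

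\textbf{2.} A descent through singular hypersurfaces shows that unobstructed maps have degree zero (section 5). The constants in this step are irrelevant.

\textbf{3.} Rigidity follows by perturbing an equality case (section 6).

\medskip
(B) Keep $\mu$ fixed and consider formally the flow $\p_tg=f^*h$, $K\p_tf=\tau(f)$, where $\tau$ is the weighted tension field. If $a_i$ are the eigenvalues of $f^*h$, the Bochner formula gives
\[ \p_t\big(S-K|df|^2\big)=|\tau(f)|^2+|\nabla df|^2+K\sum a_i^2-\sum_{i\ne j}\sec_h(e_i,e_j)\,a_ia_j . \]
This is nonnegative for $K\ge\kappa(h)$. We do not know whether this flow exists for long times, and it serves only as a guide. We replace it by discrete steps whose errors are bounded \emph{independently of the geometry of $M$}.

\medskip
(C) Stretching along graphs goes back to Schoen and Yau [SY2]. For exact forms, the weighted identity (2.2) and prescriptions of tangent type appear in [O1], [O2]; such graphs are also used in [MWXYZ] to lower Lipschitz constants. The new point here is to lose no more scalar curvature than the model does. The quantity $\scal-K|df|^2$ is familiar from the harmonic Ricci flow [M\"u]. Harmonic maps were used for Lipschitz rigidity in [LT], and for a Ricci curvature analogue of the Addendum in [DK]. The conclusion of section 5 also follows from [WWXZ]. We include a short proof with Gromov's $\mu$-bubbles [G3] and superharmonic sums in the spirit of [CL] and [BW].

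\sect{2. Weighted Scalar Curvature and Stretching along 1-Forms}

The divergence $\dv_\mu Y=e^{-\psi}\dv(e^\psi Y)$ depends on $\mu$ only. We write $\Delta_\mu=\dv_\mu\nabla$ and $\Ric_\mu=\Ric-\nabla^2\psi$. For constants $r>0$ and functions $\zeta>0$,
\[ S(rg,\mu)=S(g,\mu)/r,\qquad S(g,\zeta^2\mu)=S(g,\mu)-4\Delta_\mu\zeta/\zeta. \tag{W}\]

\stm{Lemma (2.1)}{Let $U$ be smooth, and let $\int\big(4|d\zeta|^2+(S-U)\zeta^2\big)d\mu\ge0$ for all compactly supported $\zeta$. Then $S(g,\mu')\ge U$ for some weight $\mu'$. The hypothesis holds if $S\ge U+\dv_\mu Y+\frac14|Y|^2$ for a vector field $Y$.}

\pf There is $\zeta>0$ with $-4\Delta_\mu\zeta+(S-U)\zeta\ge0$. On a compact component take the first eigenfunction, and on a non-compact one the positive solution of [FS, Theorem 1]. Now use (W). The last claim is an integration by parts. \qed

Let $\Sigma$ be a hypersurface with unit normal $\nu$, second fundamental form $A$ and weighted mean curvature $H_\mu=\tr A+\p_\nu\psi$. Let $S_\Sigma$ be its weighted scalar curvature for the weight $e^\psi dvol_\Sigma$. The Gauss equation reads
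\[ 2\big(|A|^2+\Ric_\mu(\nu,\nu)\big)=S-S_\Sigma+|A|^2+H_\mu^2 . \tag{GA}\]
For a $1$-form $\beta$ and $\ve\ge0$ put
\[ W=(1+\ve|\beta|^2)^{1/2},\qquad \xi=\beta^\sharp/W,\qquad H=\dv_\mu\xi . \]

\stm{Lemma (2.2)}{We have
\[ S(g+\ve\beta^2,\mu)\ge S(g,\mu)+\ve\Big(H^2+2\xi(H)-\tfrac14|d\beta|^2\Big),\qquad |d\beta|^2=\sum_{i,j}d\beta(e_i,e_j)^2 . \]
If $d\beta=0$, the term $\ve\tr(\nabla\xi\circ\nabla\xi)$ is nonnegative and may be added on the right.}

\pf Give $M\times\R$ the metric $g+(dz+\sqrt\ve\beta)^2$ and the density $e^\psi$. By O'Neill's formula its weighted scalar curvature is $\bar S=S-\frac\ve4|d\beta|^2$. The hypersurface $\Sigma=\{z=0\}$ has metric $g+\ve\beta^2$. Its unit normal is $\nu=v\p_z-\sqrt\ve\xi$, where $v=1/W$ and $\xi$ is lifted horizontally. Thus $H_\mu=-\sqrt\ve H$. The Killing field $\p_z$ preserves $\psi$, and its tangential part projects to $v\sqrt\ve\xi$. Hence its normal part $v$ satisfies the Jacobi equation
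\[ \Delta_\Sigma v/v+|A|^2+\Ric_\mu(\nu,\nu)=-\ve\,\xi(H), \tag{J}\]
where $\Delta_\Sigma$ is the weighted Laplacian of $\Sigma$. Since $\mu=ve^\psi dvol_\Sigma$, (W), (J) and (GA) give
\[ S(g+\ve\beta^2,\mu)=S_\Sigma-2\Delta_\Sigma v/v+|d\log v|^2=\bar S+|A|^2+\ve H^2+2\ve\,\xi(H)+|d\log v|^2 . \]
If $d\beta=0$, the ambient metric is locally a product and the shape operator is $-\sqrt\ve\,\nabla\xi$. \qed

For $\lambda,\sigma>0$ let $F(t)=\sqrt{\lambda/\sigma}\,\tan(\sqrt{\lambda\sigma}\,t)$ for $|t|<\pi/(2\sqrt{\lambda\sigma})$. Then $F'=\lambda+\sigma F^2$.

\stm{Lemma (2.3)}{Let $M$ be closed and $\alpha$ a smooth $1$-form. There is a smooth function $\phi$ such that $\beta=\alpha+d\phi$ satisfies $H=F(\phi)$. The linearization of this equation is invertible.}

\pf The linearization is elliptic with zero order coefficient $-F'<0$, hence invertible. Use the continuity method with $t\alpha$, $0\le t\le1$. Evaluating the equation at the extrema of $\phi$ bounds $|F(\phi)|$. For $\ve=0$ this suffices.

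For $\ve>0$, regard $\Sigma$ as the graph of $\sqrt\ve\phi$ in the metric $g+(dz+\sqrt\ve t\alpha)^2$, whose curvature is bounded independently of $\phi$. At a minimum of $v$, (J) gives an upper bound for
\[ \xi(H)=F'(\phi)\big(|\beta|^2-\langle t\alpha,\beta\rangle\big)/W . \]
As $F'\ge\lambda$, this bounds $\max|\beta|$. The equation is then uniformly elliptic, and the H\"older gradient and Schauder estimates [GT] complete the proof. \qed

These a priori bounds depend on $M$ and are used for existence only.

\medskip
Now let $\alpha_1,\dots,\alpha_m$ be $1$-forms with $|\alpha_a|_g\le1$. Put $g_0=g$. For $a=1,\dots,m$, apply (2.3) to $(g_{a-1},\mu,\alpha_a)$ to obtain $\phi_a,\beta_a,W_a,\xi_a,H_a$, and put $g_a=g_{a-1}+\ve\beta_a^2$. We call this a \emph{sweep}. It satisfies
\[ g_m=g+\ve\sum\beta_a^2,\qquad g_m^{-1}=g^{-1}-\ve\sum\xi_a\otimes\xi_a,\qquad s_a:=|\xi_a|^2_{g_{a-1}}=|\beta_a|^2_{g_a}<1/\ve, \]
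\[ |\phi_a|<\pi/(2\sqrt{\lambda\sigma}),\qquad \lambda|\phi_a|\le|H_a| . \tag{S1}\]
We have $\beta_a(\xi_a)=W_as_a\ge s_a$ and $s_a-\alpha_a(\xi_a)\ge s_a-\sqrt{s_a}\ge-\frac14$. Therefore
\[ 2\xi_a(H_a)=2(\lambda+\sigma H_a^2)\,(\beta_a-\alpha_a)(\xi_a)\ge2\lambda\big(s_a-\alpha_a(\xi_a)\big)-\tfrac\sigma2H_a^2 . \tag{S2}\]
From now on $\phi,\beta,\xi,H$ denote the $m$-tuples. For a tangent vector $w$, Cauchy--Schwarz gives
\[ (1-\ve)|w|_g+\ve|\beta(w)|\le(1-\ve+\ve^2)^{1/2}\,|w|_{g_m} . \tag{S3}\]
We will move $f$ only by $\ve\phi$. Then (S3) lowers the Lipschitz constant, however large $\beta$ is.

\stm{Lemma (2.4)}{Let $\xi_a$ be vector fields, $H_a=\dv_\mu\xi_a$, and let $b$ be a function. Suppose $B=b\sum\xi_a\otimes\xi_a$ has $|B|\le\frac12$, and put $g'^{-1}=g^{-1}-B$. Then
\begin{align*}
S(g',\mu)=S(g,\mu)+Q+\sum_a\Big[&\,b\big(\tr(\nabla\xi_a\circ\nabla\xi_a)+H_a^2+2\xi_a(H_a)\big)\\
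&+H_a\,\xi_a(b)+db(\nabla_{\xi_a}\xi_a)+\dv_\mu\big(\xi_a(b)\,\xi_a\big)\Big],
\end{align*}
where $|Q|\le C(n)|\nabla B|^2$.}

\pf Put $J=dvol_{g'}/dvol_g$. Expressing the connection of $g'$ by that of $g$ gives
\[ \scal_{g'}=g'^{ij}\Ric_{ij}-\nabla_i\nabla_jg'^{ij}-2g'^{ij}\nabla_i\nabla_j\log J \]
up to terms quadratic in $\nabla B$. The last term cancels in $S(g',dvol_g)$. Moreover, by (W),
\[ S(g',\mu)=S(g',dvol_g)-2\dv(g'^{-1}d\psi)-g'^{-1}(d\psi,d\psi), \]
so the terms containing $\psi$ are linear in $g'^{-1}$. Hence
\[ S(g',\mu)=S(g,\mu)-\langle\Ric_\mu,B\rangle+\dv_\mu\dv_\mu B+Q . \]
Now insert $\Ric_\mu(\xi_a,\xi_a)=\dv_\mu(\nabla_{\xi_a}\xi_a)-\xi_a(H_a)-\tr(\nabla\xi_a\circ\nabla\xi_a)$. \qed

\sect{3. Contracting Maps along Killing Fields}

In this section and the next, $M$ is closed and may have any dimension $n$.

Let $X=G/H$ be normal homogeneous, and put $R=\scal_h$. An orthonormal basis of $\mathfrak g=\R^m$ gives Killing fields $Y_1,\dots,Y_m$. The orbit maps $G\to X$ are Riemannian submersions, so
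\[ \sum\langle w,Y_a\rangle Y_a=w,\qquad \Big|\sum t_aY_a\Big|\le|t| . \]
In particular $\sum|Y_a|^2$ is constant. For a Killing field, $\frac12\nabla^2|Y|^2(w,w)=|\nabla_wY|^2-\mathrm{Rm}(Y,w,w,Y)$. Summing over $a$ gives
\[ \sum|\nabla_wY_a|^2=\Ric_h(w,w) . \tag{KI}\]
Regard $\nabla Y_a$ as a $2$-form and put $q=\sum|f^*\nabla Y_a|^2$. If $f$ is $1$-Lipschitz, then $q\le R$.

\stm{Lemma (3.1)}{Let $f$ be $1$-Lipschitz. Perform the sweep for $\alpha_a=f^*Y_a^\flat$, $\sigma=1$ and some $\lambda>0$. There is $C=C(X,\lambda)$ such that for $0<\ve<1/C$ and $r=1-\ve+C\ve^{3/2}$, the map $f'=\exp(\ve\phi)\cdot f$ is $1$-Lipschitz for $rg_m$, and
\[ S(rg_m,\mu)\ge r^{-1}\big(S(g,\mu)-\ve q-\ve m\lambda/2\big) . \]}

\pf We have $d\beta_a=2f^*\nabla Y_a$ and $g_{a-1}\ge g$. By (S2), $H_a^2+2\xi_a(H_a)\ge-\lambda/2$. So (2.2) gives the curvature estimate.

Since $\phi$ is bounded by (S1), $\exp(-\ve\phi)\,d\exp(\ve\phi)=\ve\,d\phi+O(\ve^2)d\phi$. Also $|d\phi(w)|\le2\ve^{-1/2}|w|_{g_m}$. As $G$ acts by isometries,
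\begin{align*}
|df'(w)|&\le\Big|df(w)+\ve\sum d\phi_a(w)Y_a\Big|+O(\ve^{3/2})|w|_{g_m}\\
&=\Big|(1-\ve)df(w)+\ve\sum\beta_a(w)Y_a\Big|+O(\ve^{3/2})|w|_{g_m}.
\end{align*}
Now use (S3). \qed

\stm{Proposition (3.2)}{If $f$ is $1$-Lipschitz and $S(g,\mu)>R$, then $f$ is unobstructed.}

\pf Let $S\ge R+\delta_0$ with $\delta_0>0$, and take $\lambda=\delta_0/(2m)$. For any $\delta\ge\delta_0$, (3.1) turns the lower bound $R+\delta$ into
\[ R+r^{-1}\big(\delta-\ve\delta_0/4-CR\,\ve^{3/2}\big)\ge R+(1+\ve/2)\,\delta , \]
provided $\ve$ is small in terms of $X$ and $\delta_0$. Iterate with this fixed $\ve$. \qed

\sect{4. Contracting Maps into Arbitrary Targets}

\stm{Proposition (4.1)}{Let $(X,h)$ be closed and $\kappa=\kappa(h)$. If $S(g,\mu)>\kappa|df|^2$, then $f$ is unobstructed.}

Fix $K>\kappa$ with $S>K|df|^2$, and an isometric embedding $X\subset\R^m$. Let $\mathit{II}$ be its second fundamental form and $\pi$ the nearest point projection. We will choose first a small $\sigma\in(0,\frac1{10})$ and then a large $\lambda>K$. Given these, take a smooth nondecreasing function $\Theta$ on $[0,\infty)$ with
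\[ \Theta=K/\lambda\ \text{ near }0,\qquad \Theta=1\ \text{ on }[\tfrac1{16},\infty),\qquad t\,\Theta'(t)\le\sigma\,\Theta(t), \]
and put $V(t)=\lambda\int_0^t\Theta$. Thus $V(t)=Kt$ near $0$, and $K\le V'\le\lambda$.

Constants $C$ depend only on $n$, $K$ and the embedded manifold $X$. Constants $C_\sigma$ depend also on $\sigma$. The constants in $O(\cdot)$, and the required smallness of $\ve$, may depend in addition on $\lambda$ and $\Theta$. \emph{None of them depends on $M,g,\mu,f$ or $\delta$.}

\stm{Lemma (4.2)}{There are $\sigma$, $\lambda$ and $c>0$ such that the following holds for small $\ve>0$. Let $f$ be $1$-Lipschitz, $e=|df|^2_g$ and $S(g,\mu)\ge V(e)+\delta$. Then there are $g',\mu'$ and a $(1-\ve/4)$-Lipschitz map $f':(M,g')\to X$ homotopic to $f$ such that, with $e'=|df'|^2_{g'}$,
\[ S(g',\mu')\ge V(e')+\delta+c\,\ve\,e'^2-O(\ve^{3/2}). \]}

\pf \textbf{1. The deformation.} Note that $e\le n$. Perform the sweep for $\alpha_a=df^a$, where $f^a$ are the components of $f$ in $\R^m$. Put $s=\sum s_a$, $\theta=\Theta(s)$ and
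\[ g'^{-1}=g^{-1}-\ve\theta\sum\xi_a\otimes\xi_a,\qquad f'=\pi(f+\ve\phi). \]
Then $g\le g'\le g_m$ and $d(f+\ve\phi)=(1-\ve)df+\ve\beta$. This differential has operator norm at most $1-\ve/3$ for $g'$. Indeed, where $s\ge\frac1{16}$ we have $g'=g_m$ and use (S3). Elsewhere $|\beta(w)|\le\frac13|w|_g$. By (S1), for large $\lambda$ the operator norm of $d\pi$ at $f+\ve\phi$ is at most $1+C\ve|\phi|\le1+\ve/12$. This proves the Lipschitz bound.

\medskip
\textbf{2. The region $s\ge100n$.} Near this set $g'=g_m$. Since $2\sum df^a(\xi_a)\le s+n$, (2.2) and (S2) give $S(g',\mu)\ge S(g,\mu)+\ve\lambda(s-n)$. Moreover
\[ \sqrt{e'}\le(1+\ve/12)(\sqrt e+\ve\sqrt s). \]
This implies $e'\le e+\ve s/2$, and also $e'\le e+O(\sqrt\ve)$ because $s<m/\ve$. As $V'\le\lambda$,
\[ S(g',\mu)\ge V(e')+\delta+49n\lambda\,\ve . \tag{E1}\]

\textbf{3. Expansion on $U=\{s<100n\}$.} Here norms and $\nabla$ refer to $g$. Put
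\[ A_a=\nabla\xi_a,\qquad D^2=\sum|\xi_a-\nabla f^a|^2,\qquad Z=\mathit{II}(df,df),\qquad \bar\theta=\Theta(e), \]
and $|A|^2=\sum|A_a|^2$. On $U$ we have $W_a^{-2}=1-\ve s_a=1+O(\ve)$. By induction on $a$, we get $g_a=g+O(\ve)$ and $\beta_a=\xi_a^\flat+O(\ve)$, and the connection of $g_a$ differs from $\nabla$ by $O(\ve)|A|$. Since $\beta_a$ is closed, $A_a$ is symmetric up to $O(\ve)|A|$. It follows that $\nabla s=2\sum A_a\xi_a+O(\ve)|\xi||A|$. Using $0\le s\Theta'(s)\le\sigma\theta$ we obtain
\[ \sum d\theta(A_a\xi_a)\ge-O(\ve)|A|^2,\qquad \Big|\sum H_a\,\xi_a(\theta)\Big|\le2\sigma\theta\big(|A|^2+|H|^2\big). \]
Apply (2.2) to pass from $g$ to $g_m$. Then apply (2.4), with base metric $g_m$ and $b=\ve(\theta-1)$, to pass to $g'$. The terms $H_a^2+2\xi_a(H_a)$ get the total coefficient $\ve\theta$. With (S2) and $Y_1=\sum\xi_a(\theta)\xi_a$ this gives
\begin{align*}
\ve^{-1}\big(S(g',\mu)-S(g,\mu)\big)\ge{}&\theta(1-3\sigma)\big(|A|^2+|H|^2\big)+2\lambda\theta\,\langle\xi,\xi-\nabla f\rangle\\
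&+\sigma\theta|A|^2+\dv_\mu Y_1-O(\ve)(1+|A|^2).
\end{align*}
On $U$ both $\phi$ and $d\phi=\beta-df$ are bounded. So the first variation of the energy density gives
\[ \ve^{-1}(e'-e)=2\langle\nabla f,\xi-\nabla f\rangle+2\langle\phi,\tr Z\rangle-\theta\sum|df(\xi_a)|^2+O(\ve), \]
and $V(e')-V(e)=\lambda\bar\theta\,(e'-e)+O(\ve^2)$. Since $\Theta$ is nondecreasing and $s=|\xi|^2(1+O(\ve))$,
\[ 2\langle\theta\xi-\bar\theta\nabla f,\xi-\nabla f\rangle=(\theta+\bar\theta)D^2+(\theta-\bar\theta)(|\xi|^2-e)\ge(\theta+\bar\theta)D^2-O(\ve). \]
Together with $\lambda\bar\theta\ge K$ we arrive at
\begin{align*}
\ve^{-1}\big(S(g',\mu)-V(e')-\delta\big)\ge{}&\theta(1-3\sigma)\big(|A|^2+|H|^2\big)+\lambda(\theta+\bar\theta)D^2 \tag{E2}\\
&-2\lambda\bar\theta\,|\phi|\,|\tr Z|+K\theta\sum|df(\xi_a)|^2\\
&+\sigma\theta|A|^2+\dv_\mu Y_1-O(\ve)(1+|A|^2).
\end{align*}

\textbf{4. Recovering the curvature of $X$.} The sharp constant requires us to extract $|Z|^2$ from $|A|^2$. This is possible modulo a divergence. Let $z_{bc}=(z^a_{bc})\in\R^m$ be the value of $\mathit{II}$, at the point $f(x)$, on the tangential parts of the $b$-th and $c$-th basis vectors. Then
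\[ Z=\sum z_{bc}\,df^b\otimes df^c,\qquad \sum_az^a_{bc}\,df^a=0 . \]
The second identity gives $|\sum_az^a_{bc}\xi_a|\le CD$. We also differentiate it. Since $Z$ is the normal part of the Hessian of $f:M\to\R^m$, this gives
\[ \sum_{a,b,c}dz^a_{bc}(\nabla f^c)\,\langle\nabla f^a,\nabla f^b\rangle=-|Z|^2 . \]
Fix a cut-off function $\chi:\R\to[0,1]$ with $\chi=1$ on $[0,25n]$ and $\chi=0$ on $[50n,\infty)$, and put
\[ Y_2=\theta\,\chi(s)\sum_{a,b,c}z^a_{bc}\,\langle\xi_a,\xi_b\rangle\,\xi_c . \]
We compute $\dv_\mu Y_2$, using that $|\xi|$, $e$ and $D$ are at most $C$ on $U$.
\begin{itemize}
\item The derivative of $\xi_a$ contributes $\theta\chi\langle A,Z\rangle$, with an error at most $C\theta D|A|$.
\item The derivative of $z$ contributes $-\theta\chi|Z|^2$, with an error at most $C\theta D(e+D)$.
\item All other terms contain the factor $\sum_az^a_{bc}\xi_a$. Since $\dv_\mu\xi_c=H_c$ and $|\xi|\,|d(\theta\chi)|\le C\theta|A|$, they are bounded by $C\theta D(|A|+|H|)$.
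\end{itemize}
Where $\chi\ne1$ we have $D\ge1$, so $\chi$ may be dropped at the cost of errors of the same kind. Hence
\[ 2\,\big|\dv_\mu Y_2-\theta\big(\langle A,Z\rangle-|Z|^2\big)\big|\le\sigma\theta\big(|A|^2+|H|^2+e^2\big)+C_\sigma\theta D^2 . \]
Now use $|A|^2\ge|Z|^2+2(\langle A,Z\rangle-|Z|^2)$ on the portion $\theta(1-4\sigma)|A|^2$ of (E2). With $Y=Y_1+2(1-4\sigma)Y_2$ we get
\[ \ve^{-1}\big(S(g',\mu)-V(e')-\delta\big)\ge\Gamma+\sigma\theta|A|^2+\dv_\mu Y-O(\ve)(1+|A|^2), \tag{E3}\]
where
\begin{align*}
\Gamma={}&\theta\Big[(1-4\sigma)\big(|Z|^2+|H|^2\big)+K\sum|df(\xi_a)|^2-\sigma e^2+(\lambda-C_\sigma)D^2\Big]\\
&+\lambda\bar\theta\big(D^2-2|\phi|\,|\tr Z|\big).
\end{align*}

\textbf{5. Positivity of $\Gamma$.} Suppose first that $D\le\sigma\sqrt e$. Then $|s-e|\le C\sigma e$, so $\bar\theta\le(1+C\sigma)\theta$. Also $\sum|df(\xi_a)|^2\ge|f^*h|^2-C\sigma e^2$. Since $\lambda|\phi|\le|H|$ and $|Z|\le Ce$,
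\[ \theta(1-4\sigma)|H|^2-2\lambda\bar\theta\,|\phi|\,|\tr Z|\ge-\theta\big(|\tr Z|^2+C\sigma e^2\big). \]
The Gauss equation of $X\subset\R^m$ and (K) give $|\tr Z|^2-|Z|^2\le\kappa|f^*h|^2$. Thus, for $\lambda\ge C_\sigma$,
\[ \Gamma\ge\theta\big((K-\kappa)|f^*h|^2-C\sigma e^2\big)\ge\theta\,\frac{K-\kappa}{2n}\,e^2 . \]
The last inequality uses $e^2\le n|f^*h|^2$ and fixes our choice of $\sigma$.

Suppose next that $D\ge\sigma\sqrt e$. By (S1), for large $\lambda$ we have $2|\phi||\tr Z|\le C|\phi|D^2/\sigma^2\le D^2$ and $(\lambda-C_\sigma)D^2\ge2e^2$. So $\Gamma\ge\theta e^2$. This fixes $\lambda$.

As $\theta\ge K/\lambda$, in both cases $\Gamma\ge ce^2$ for a constant $c>0$. We take $c\le\lambda/n$.

\medskip
\textbf{6. Changing the weight.} The smooth field $Y$ is supported in $U$, and $|Y|=O(1+|A|)$. For small $\ve$, the term $\sigma\theta|A|^2$ in (E3) absorbs all terms $O(\ve)|A|^2$. Hence (E1) and (E3) give, on all of $M$,
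\[ S(g',\mu)\ge V(e')+\delta+c\,\ve\,e^2-O(\ve^2)+\dv_\mu(\ve Y)+\tfrac14|\ve Y|^2_{g'} . \]
Since $e'\le e+O(\sqrt\ve)$ everywhere, (2.1) finishes the proof. \qed

\noindent\textbf{Proof of (4.1)}\quad Scale $g$ up until $f$ is $1$-Lipschitz and $V(e)=Ke$ on $M$. Then $S\ge V(e)+\delta_0$ for some $\delta_0>0$. As $|tV'(t)-V(t)|=O(t^2)$, there is $\eta\in(0,\frac14]$ such that, for $r=1-\eta\ve$,
\[ rV(t/r)\le V(t)+c\,\ve\,t^2\qquad(0\le t\le n). \]
Given data as in (4.2) with $\delta\ge\delta_0$, apply (4.2) and replace $g'$ by $rg'$. The map $f'$ remains $1$-Lipschitz, and
\[ S(rg',\mu')-V(e'/r)\ge r^{-1}\big(\delta-O(\ve^{3/2})\big)\ge(1+\eta\ve/2)\,\delta , \]
if $\ve$ is also small in terms of $\delta_0$. Iterating with this fixed $\ve$ makes $\delta$ arbitrarily large. \qed

\sect{5. Descent through Singular Hypersurfaces}

Let $\|\cdot\|$ denote the sum of the singular values of a linear map. Call a smooth map $G:N\to\R^k$ \emph{tame} if it is proper and $|dG|=o(|G|^2)$ at infinity.

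\stm{Proposition (5.1)}{Let $(N^k,g,\mu)$ be oriented and without boundary, not necessarily complete, and let $G:N\to\R^k$ be tame. If $S+\omega|G|^2-2\|dG\|\ge\delta$ for some $\omega<1$ and $\delta>0$, then $\deg G=0$.}

\pf We use induction on $k$. For $k=0$ the inequality says that $N$ is empty.

\medskip
\textbf{1. Truncation.} Let $k\ge1$. We may assume $\omega>\frac12$. After a small translation of $G$ and a change of $\omega$ and $\delta$, we may also assume that $0$ is a regular value of $G_1$. Fix $\omega'\in(\omega,1)$.

Let $b_1:(-2,2)\to\R$ be an odd diffeomorphism with $b_1'\ge1$, $b_1(t)=t$ on $[-1,1]$ and $b_1(t)=(2-t)^{-2}$ near $2$. For large $\ell$ put $b(t)=\ell\,b_1(t/\ell)$, so that $0\le b'-1\le Cb^2/\ell^2$. On the precompact set
\[ \Omega=\{|G_1|<2\ell,\ |G_i|<3\ell\text{ for }i\ge2\} \]
we have $\sup|dG|=o(\ell^2)$. For $y=(y_2,\dots,y_k)$ put
\[ \hat G=(p,G'),\qquad p=b(G_1),\qquad G'=\big(b(G_i-y_i)\big)_{i\ge2}. \]
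Wherever $\hat G$ is defined, $|G|\le|\hat G|+|y|$ and $\|d\hat G\|\le\|dG\|+o(1)|\hat G|^2$. So we can fix $\ell$ such that, for all small $y$,
\[ S+\omega'|\hat G|^2-2\|d\hat G\|\ge\delta/2 . \tag{D1}\]

\textbf{2. The hypersurface.} Let $E_0=\Omega\cap\{G_1<0\}$. Among subsets $E\subset\Omega$, minimize the weighted perimeter in $\Omega$ plus $\int_{E\triangle E_0}|p|\,d\mu$. A minimizer exists by local compactness in $BV$ and Fatou's lemma. By the regularity theory for almost minimizing boundaries (cf. [T], [Mo]), $\p E\cap\Omega$ consists of a smooth hypersurface $\Sigma$ and a relatively closed singular set of Hausdorff dimension $\le k-8$.

Let $\Omega'=\Omega\cap\{|G_i|\le5\ell/2\text{ for }i\ge2\}$. We claim that $E=E_0$ near the points of $\Omega'$ where $|G_1|$ is close to $2\ell$. Let $2\ell-G_1(x)$ be small. On a ball $B_\rho(x)\subset\Omega$ of comparable radius we have $p\ge c\rho^{-2}$. Put $u(t)=\mu(E\cap B_t(x))$. Comparison with $E\setminus B_t(x)$ and the isoperimetric inequality give
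\[ u'\ge c\big(u^{(k-1)/k}+\rho^{-2}u\big)\qquad\text{for almost all }t<\rho\text{ with }u(t)>0 . \]
The second term makes $u(\rho/2)$ exponentially small in $1/\rho$. The first term then forces $u(\rho/4)=0$. Near $G_1=-2\ell$ argue with the complement of $E$. This proves the claim.

Hence $\p E\cap\Omega'$ is compact, and so is its singular part $\Sigma_0$. Choose a small $y$ outside the null set $(G_2,\dots,G_k)(\Sigma_0)$. Put
\[ \Sigma'=\Sigma\cap\{|G_i-y_i|<2\ell\text{ for }i\ge2\}. \]
On $\Sigma'$, the function $|G'|$ is bounded away from $0$ near $\Sigma_0$. Pull back by $G'$ a $(k-1)$-form of integral one supported near $0$, and apply Stokes' theorem to the current $E-E_0$. This shows that $G'|_{\Sigma'}$ has local degree $\pm\deg G$ over $0$.

On $\Sigma$ we have $H_\mu=-p$. The second variation formula and (GA) give, for compactly supported $\zeta$ and the induced weight,
\[ \int_\Sigma2|d\zeta|^2+S_\Sigma\zeta^2\ge\int_\Sigma T\zeta^2,\qquad T:=S+p^2-2|\p_\nu p| . \tag{D2}\]
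On $\Sigma'$ the function $T$ is bounded. Since $\|d\hat G\|\ge|\p_\nu p|+\|d(G'|_\Sigma)\|$, (D1) gives
\[ T+\omega'|G'|^2-2\|d(G'|_\Sigma)\|\ge\delta/2 . \tag{D3}\]

\textbf{3. Sending the singular set to infinity.} From now on derivatives are taken along $\Sigma$. If $\Sigma_0=\emptyset$, put $w=\vartheta=1$ in what follows. Otherwise $k\ge8$. Embed a neighborhood of $\bar\Omega$ isometrically in a Euclidean space. As $\mathcal H^{k-7}(\Sigma_0)=0$, for each $\gamma>0$ we can cover $\Sigma_0$ by finitely many Euclidean balls $B_{r_j}(x_j)$, with $x_j\in\Sigma_0$ and $\sum r_j^{k-7}\le\gamma$. Put
\[ w=1+\sum r_j^{k-7}\,d_j^{\,4-k},\qquad d_j=|x-x_j| . \]
The $(k-1)$-manifold $\Sigma'$ has bounded mean curvature vector in the Euclidean space, and $d\psi$ is bounded on it. Therefore
\[ \Delta_\Sigma\,d_j^{\,4-k}\le-(k-4)\,d_j^{\,2-k}+C\,d_j^{\,3-k}\le-\Lambda\,d_j^{\,4-k}+C_\Lambda \]
for every $\Lambda>0$. Given $\Lambda$, we take $\gamma$ so small that $-\Delta_\Sigma w\ge\Lambda(w-1)-\delta/4$. Put $q=\frac12|d\log w|$. The inequality $\int|d\zeta|^2\ge-\int\zeta^2\Delta_\Sigma\sqrt w/\sqrt w$ then gives
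\[ \int_{\Sigma'}2|d\zeta|^2\ge\int_{\Sigma'}\big(2q^2+\Lambda(1-1/w)-\delta/4\big)\zeta^2 . \tag{D4}\]

On $B_{3r_j}(x_j)$ we have $w\ge c\,r_j^{-3}\ge2$. Smooth the minimum of the usual cut-off functions of these balls. This gives $\vartheta$ with $0\le\vartheta\le1$, $\vartheta=0$ near $\Sigma_0$, $\vartheta=1$ off $\bigcup B_{3r_j}(x_j)$, and $|d\vartheta|\le Cw^{1/3}$. Fix a smooth function $\chi$ on $[1,\infty)$ with $\chi=1$ on $[1,2]$, $0\le\chi'\le\chi/t$ and $\chi\ge t/4$. Define
\[ N'=\Sigma'\cap\{\vartheta>0\},\qquad G''=\vartheta^{-2}\sqrt{\chi(w)}\;G' . \]
The map $G'':N'\to\R^{k-1}$ is proper. For small $\gamma$, the set $\{w\ge2\}$ lies in a fixed neighborhood of $\Sigma_0$ on which $|G'|\ge c$. Elsewhere $G''=G'$. Hence $\deg G''=\pm\deg G$.

We have $|dG'|\le C(1+|G'|^{3/2})$. On $\{w\ge2\}$ this yields
\[ \|dG''\|\le q\,|G''|+C|G''|^{5/3}, \]
with $C$ independent of $\Lambda$ and of the covering. Since $q$ is bounded on $N'$, the map $G''$ is tame. Moreover,
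\[ T+2q^2+\Lambda(1-1/w)+\omega'|G''|^2-2\|dG''\|\ge\delta/2\qquad\text{on }N' . \]
On $\{w<2\}$ this follows from (D3). On $\{w\ge2\}$ the left hand side is at least
\[ \Lambda/2-C+(\omega'-\tfrac12)|G''|^2-C|G''|^{5/3}, \]
so it suffices to choose $\Lambda$ large. Adding (D2) and (D4), we obtain
\[ \int_{N'}4|d\zeta|^2+\big(S_\Sigma+\omega'|G''|^2-2\|dG''\|-\delta/4\big)\zeta^2\ge0 . \]
Approximate $\|dG''\|$ uniformly by a smooth function and apply (2.1). This gives a weight on $N'$ for which $G''$ satisfies the hypotheses of (5.1), with $\omega'$ and $\delta/8$. By induction, $\deg G''=0$. \qed

\stm{Corollary (5.2)}{An unobstructed map between closed connected oriented $n$-manifolds has degree zero.}

\pf Fix a chart $x$ of $X$ whose image contains $[-2,2]^n$. For a $1$-Lipschitz map $f$ let $N=\{|x_i\circ f|<2\text{ for all }i\}$ and $G_i=b_1(x_i\circ f)$. Then $G$ is proper, $\deg G=\pm\deg f$, and $\|dG\|\le C(X)(1+|G|^{3/2})$. So (5.1) applies with $\omega=\frac12$ as soon as $S$ exceeds a constant depending only on $X$. \qed

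\sect{6. Extremality and Rigidity}

\noindent\textbf{Proof of the Addendum}\quad Suppose that the first eigenvalue is positive. By (2.1) there is a weight with $S>\kappa(h)|df|^2$. This contradicts (4.1) and (5.2).

In case (i), the metric $\bar h=\Ric_h$ is parallel. Locally it arises from $h$ by rescaling the Einstein factors. So $\sec_{\bar h}\ge0$ and $\Ric_{\bar h}=\bar h$, and thus $\kappa(\bar h)\le1$. Use $\bar h$ as the target metric, and assume $\scal_g\ge|df|^2$. The first eigenvalue of $-4\Delta+\scal_g-|df|^2$ is then $\ge0$, and hence equal to $0$. So $\scal_g=|df|^2$, and the first eigenfunction is constant.

The same eigenvalue is $\le0$ for all other metrics and all homotopic maps. Its first variation
\[ \frac1{vol(M)}\int_M\langle f^*\bar h-\Ric_g,\dot g\rangle+2\langle\tau(f),\dot f\rangle \]
therefore vanishes. Hence $f$ is harmonic and $\Ric_g=f^*\bar h$. The Bochner formula of [ES] and (K) give
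\[ 0\ge\int_M|\nabla df|^2+\big(1-\kappa(\bar h)\big)|f^*\bar h|^2 . \]
So $\nabla df=0$, and $f$ has constant rank. This rank is $n$ because $\deg f\ne0$. Thus $f$ is a totally geodesic covering. \qed

\noindent\textbf{Proof of the Theorem}\quad In case (i) we have $\scal_g\ge\scal_h\ge\tr_gf^*\Ric_h$. By the Addendum both inequalities are equalities. As $\Ric_h>0$, all singular values of $df$ equal $1$.

In case (ii) put $R=\scal_h$. By (2.1), (3.2) and (5.2), the first eigenvalue of $-4\Delta_\mu+S$ is at most $R$ for every metric and weight on $M$ which admit a $1$-Lipschitz map homotopic to $f$. For $\mu=dvol_g$ this gives $\scal_g=R$.

To prove rigidity, apply (3.1) to $(g,dvol_g,f)$ with fixed $\lambda$, and let $\ve\to0$. By (2.3) and the implicit function theorem at $\ve=0$, we may take the sweep to depend smoothly on $\ve$. In particular $g_m=g+O(\ve)$, where the constants may now depend on all the data. Let $\bar q$ be the mean value of the function $q$ from section 3. By (3.1) and first order perturbation theory, the first eigenvalue for $(rg_m,dvol_g)$ is at least
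\[ r^{-1}\big(R-\ve\bar q-\ve m\lambda/2-O(\ve^2)\big)=R+\ve\big(R-\bar q-m\lambda/2\big)+O(\ve^{3/2}). \]
It is also at most $R$. As $\lambda>0$ is arbitrary, $\bar q\ge R$, and so $q=R$ everywhere.

Let $t_i\le1$ be the singular values of $df$ at a point, and $(e_i)$ a corresponding orthonormal frame of $X$. Then
\[ 0=R-q=\sum_{a,i,j}(1-t_i^2t_j^2)\,\langle\nabla_{e_i}Y_a,e_j\rangle^2\ge\sum_i(1-t_i^2)\Ric_h(e_i,e_i) \]
by (KI). If $\Ric_h>0$, all $t_i$ equal $1$. So in both cases $f$ is a local isometry, and hence a Riemannian covering. \qed

\end{document}
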